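\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\d}{{\rm d}}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Self-attracting Brownian paths, long memory and localization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}{\small {\bf Abstract:}
Weight a Brownian path by $\exp\{\alpha\iint g(t-s)V(W_t-W_s)\,\d s\,\d t\}$, where $V$ is an attractive potential vanishing at infinity. In the mean-field model, where $g$ is spread evenly over the whole time horizon, the path can be trapped in a bounded region. In the polaron, where $g$ decays exponentially, it diffuses at every coupling. We determine how much memory is needed for a fixed integrable kernel $g$ to trap the path. For regular kernels, and potentials that are mixtures of Gaussians, this happens at some coupling if and only if the random walk with step density proportional to $g(|t|)$ is transient.

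For $g(t)\asymp t^{-\gamma}$ and a potential with decay exponent $\kappa$ there are three regimes. If $\gamma\ge2$, the path rescales to a nondegenerate Brownian motion at every coupling. If $\gamma\le 2-\kappa/2$, its mean square displacement is bounded at every coupling. In between there is a self-trapping phase transition: the path diffuses at weak coupling, and it is localized exactly when $\alpha$ exceeds a positive and finite critical value.}
\end{quote}

\section{Motivation and Introduction}

\subsection{Motivation}
Let $\P$ be the law of a $d$-dimensional Brownian motion $W$ with $W_0=0$. Given a memory kernel $g\ge0$, a potential $V\ge0$ vanishing at infinity and a coupling constant $\alpha>0$, we study the path measures
\begin{equation}\label{model}
\d\widehat\P_T=\frac1{Z_T}\exp\bigg\{\alpha\iint_{0<s<t<T}g(t-s)\,V(W_t-W_s)\,\d s\,\d t\bigg\}\,\d\P
\end{equation}
for large $T$. The weight rewards a path for returning to places it has visited. It depends only on increments, so a path that stays in a bounded region has been trapped by nothing but its own history. We put
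$$
D(T)=\frac1d\,\widehat\E_T|W_T|^2 ,
$$
and call the model {\it localized} if $D$ is bounded and {\it diffusive} if $D(T)/T$ has a positive limit.

Two choices of $g$ are well understood for $d=3$ and $V(x)=1/|x|$. If $g$ is the constant $1/T$, the exponent is a functional of the occupation measure $L_T=\frac1T\int_0^T\delta_{W_s}\d s$. Using their translation invariant compactification, Mukherjee and Varadhan \cite{MV16} showed that $L_T$ concentrates near the shifts of a single profile. Bolthausen, K\"onig and Mukherjee \cite{BKM} went on to show that the shift stays tight. If $g(t)=e^{-t}$, then \eqref{model} is the polaron measure, which the mean-field model is meant to approximate. It is diffusive for every $\alpha$ (see \cite{MV20}, \cite{BP22}). Its effective mass grows like $\alpha^4$ (see \cite{BMSV}, \cite{BrS}, \cite{Br}), but there is no localization transition (see also \cite{LMM}).

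The mean-field kernel, however, changes with $T$. One would like to know whether a fixed integrable kernel can trap the path, how slowly it has to decay, and whether trapping sets in through a phase transition. This is the path space form of the self-trapping problem, which Spohn \cite{Sp86} related to the roughening of an interface with long range forces. If $g$ is the Laplace transform of a density of order $\omega^{\gamma-1}$ near zero, then $g(t)\asymp t^{-\gamma}$, and \eqref{model} describes a particle coupled to a Bose field with this distribution of frequencies. The exponent $\gamma=2$ is the ohmic case.

To our knowledge, no localized phase has been established for \eqref{model} with bounded $V$ and integrable $g$. The central limit theorems of \cite{BS05}, \cite{Gu06}, \cite{Mu22} and \cite{BP22} require, in the setting of \eqref{model}, at least $\int t\,g(t)\,\d t<\infty$. The upper bounds of \cite{Se24} and \cite{BSS} concern the size of the diffusion constant at strong coupling. Long memory is known to break the reflection symmetry of a path held in a double well \cite{OS}, and to cause superdiffusion when the interaction is repulsive \cite{SS}. The closest analogues of our problem are the one-dimensional Ising and rotator models with long range forces (\cite{Dy}, \cite{KP}). There the spins take values in a compact space, whereas our path can switch off the interaction by moving away.

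We answer these questions for potentials that are mixtures of Gaussians, such as $e^{-|x|^2/2}$ and $(1+|x|^2)^{-\lambda/2}$. For regular kernels we show in Theorem \ref{T:loc} that
\begin{equation}\label{criterion}
\text{the model is localized for some }\alpha\quad\Longleftrightarrow\quad\int^\infty\frac{\d t}{t^3g(t)}<\infty .
\end{equation}
This is the condition for the random walk with step density proportional to $g(|t|)$ to be transient. If $g(t)\asymp t^{-\gamma}$ with $\gamma>1$, and $\E V(W_r)\asymp r^{-\kappa/2}$, then Theorem \ref{T:phase} gives the following picture.
\begin{center}
\begin{tabular}{c|c|c}
memory & small $\alpha$ & large $\alpha$\\ \hline
$\gamma\ge2$ & diffusive & diffusive\\
$2-\kappa/2<\gamma<2$ & diffusive & localized\\
$\gamma\le2-\kappa/2$ & localized & localized
\end{tabular}
\end{center}
The first and last rows hold for all $\alpha>0$, and both borderline exponents are included. In the middle row the model is localized exactly for $\alpha>\alpha_c$, and for $\alpha\le\alpha_c$ the path spreads at least polynomially. We do not prove that the diffusive phase extends all the way up to $\alpha_c$.

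\subsection{A self-generated electrical network: The central idea}
As observed in \cite{MV20}, expanding the exponential in \eqref{model} writes $\widehat\P_T$ as a mixture of Gaussian measures. Each of them is described by an electrical network, consisting of the time axis and of finitely many edges that join pairs of times. The variance of an increment is the effective resistance between its endpoints. An edge is more likely to be present if the resistance between its endpoints is already small, so the network reinforces itself. The resulting stochastic monotonicity was used for the polaron in \cite{BMSV}. For related arguments see \cite{BP23} and \cite{Se24b}.

Suppose that typical resistances within a time interval of length $\ell$ are of order $K$. Two neighboring intervals are then joined by about
$$
N=\alpha\,\ell^2g(\ell)\,\E V(W_K)
$$
edges. If $N$ is large, doubling $\ell$ should increase $K$ only by a fraction $1/N$. Summing over dyadic scales suggests \eqref{criterion}. If instead $K\approx\ell$, as for Brownian motion, then $N\approx\alpha\ell^{2-\gamma-\kappa/2}$, which suggests the second threshold.

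Each regime needs its own argument. For localization we follow the dyadic scheme of Dyson \cite{Dy}. The part of his block magnetization is played by a quantity that measures how much of an interval lies at bounded resistance from a common center. At weak coupling we bound the influence of the past on the future uniformly over all pasts. The estimate closes because the path is Brownian at all times not covered by an edge. At $\gamma=2$ we compare with critical long range percolation and show that resistances grow fast enough to suppress the long edges.

The article is arranged as follows. Section \ref{S:networks} introduces the networks and proves an invariance principle, with a variance that may vanish. Section \ref{S:loc} contains a finite volume criterion for localization and the proof of \eqref{criterion}. Section \ref{S:diff} gives two sufficient conditions for diffusive behavior. In Section \ref{S:phase} we apply these results to power law kernels.

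\section{Path measures and random networks}\label{S:networks}

\subsection{The class of interactions}
Throughout, $g\colon[0,\infty)\to[0,\infty)$ is nonincreasing with $0<\int_0^\infty g<\infty$, and $G(t)=\int_t^\infty g$. The potential has the form
\begin{equation}\label{V}
V(x)=\int_{(0,\infty)}e^{-c|x|^2/2}\,m(\d c),\qquad 0<\int(1+c)\,m(\d c)<\infty ,
\end{equation}
for a positive measure $m$. We write $m_1=\int c\,m(\d c)$ and
\begin{equation}\label{v}
v(r)=\E V(W_r)=\sup_{z\in\R^d}\E V(W_r-z)=\int(1+cr)^{-d/2}\,m(\d c).
\end{equation}
We say that $V$ has {\it decay exponent} $\kappa\in(0,d]$ if $v(r)\asymp r^{-\kappa/2}$ for $r\ge1$. Here $\asymp$ means that the ratio is bounded above and below by positive constants. For $e^{-|x|^2/2}$ we have $\kappa=d$. For $(1+|x|^2)^{-\lambda/2}$ with $\lambda\ne d$ we have $\kappa=\min(\lambda,d)$. Finally, we set $D^*(\ell)=\sup_{T\le\ell}D(T)$.

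\subsection{Networks and their resistances}
An {\it edge} is a triple $e=(s,t,c)$ with endpoints $s<t$ and conductance $c>0$. A {\it network} is a finite set $\xi$ of edges. For an interval $I$, we denote by $\xi_I$ the set of edges of $\xi$ with both endpoints in $I$. The energy of an absolutely continuous function $\varphi\colon\R\to\R$ is
$$
\Ecal_\xi(\varphi)=\int\varphi'(t)^2\,\d t+\sum_{(s,t,c)\in\xi}c\,\big(\varphi(t)-\varphi(s)\big)^2 .
$$
For a compactly supported signed measure $\nu$ of total mass zero, put
\begin{equation}\label{norm}
\|\nu\|_\xi^2=\sup_\varphi\big\{2\nu(\varphi)-\Ecal_\xi(\varphi)\big\}=\sup_\varphi\frac{\nu(\varphi)^2}{\Ecal_\xi(\varphi)},\qquad R_\xi(s,t)=\|\delta_t-\delta_s\|^2_\xi .
\end{equation}
This is a Hilbert norm, and $R_\xi$ is the effective resistance. A time is {\it uncovered} if it does not lie strictly between the endpoints of any edge.

\begin{lemma}\label{L:net}
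\begin{enumerate}
\item[(i)] The norm $\|\nu\|_\xi$ decreases when edges are added. Moreover $R_\xi$ is a metric, and $R_\xi(s,t)\le|t-s|$.
\item[(ii)] If $e=(s,t,c)$, then
$$
\|\nu\|^2_{\xi\cup\{e\}}=\|\nu\|_\xi^2-\frac{\langle\nu,\delta_t-\delta_s\rangle_\xi^2}{R_\xi(s,t)+1/c}.
$$
\item[(iii)] Let $\nu_i$ be supported in an interval $I_i$, and suppose that almost every point lies in at most $n$ of these intervals. Then $\|\sum_i\nu_i\|_\xi^2\le n\sum_i\|\nu_i\|^2_{\xi_{I_i}}$.
\item[(iv)] If $U$ is the set of uncovered times in $[0,T]$, then $R_\xi(0,T)\ge|U|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) are standard, see \cite[Chapter 2]{LP}; (ii) is the formula for the inverse of a rank one perturbation. For (iii), let $\Ecal_i(\varphi)$ be the part of the energy that comes from $I_i$ and the edges in $\xi_{I_i}$. Then $\nu_i(\varphi)\le\|\nu_i\|_{\xi_{I_i}}\Ecal_i(\varphi)^{1/2}$ and $\sum_i\Ecal_i\le n\Ecal_\xi$, and we apply the Cauchy--Schwarz inequality. For (iv), take $\varphi'=\1_U$ in \eqref{norm}.
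\end{proof}

\subsection{The Gaussian representation and stochastic domination}
For a network $\xi$ let
$$
\d\P_\xi=\frac1{\Phi(\xi)}\exp\Big\{-\frac12\sum_{(s,t,c)\in\xi}c\,|W_t-W_s|^2\Big\}\,\d\P ,
$$
with $\Phi(\xi)$ the normalization. Under $\P_\xi$ the coordinates of $W$ are independent centered Gaussian processes, and each coordinate of $W_t-W_s$ has variance $R_\xi(s,t)$. In particular, for $e=(s,t,c)$,
\begin{equation}\label{ratio}
\frac{\Phi(\xi\cup\{e\})}{\Phi(\xi)}=\big(1+cR_\xi(s,t)\big)^{-d/2}.
\end{equation}

Let $\lambda(\d e)=\alpha\,g(t-s)\,\d s\,\d t\,m(\d c)$. For a bounded interval $I$, let $\Pi_I$ be the Poisson process of edges inside $I$ with intensity $\lambda$, and let $\Gamma_I$ be the probability measure proportional to $\Phi(\xi)\,\Pi_I(\d\xi)$. We write $E$ and $P$ for expectations and probabilities concerning networks. Expanding the exponential in \eqref{model} gives
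\begin{equation}\label{mixture}
\widehat\P_T=\int\P_\xi\;\Gamma_{[0,T]}(\d\xi),\qquad D(T)=\int R_\xi(0,T)\;\Gamma_{[0,T]}(\d\xi).
\end{equation}
In the resulting joint law, given the path, the pairs of endpoints form a Poisson process of intensity $\alpha g(t-s)V(W_t-W_s)\,\d s\,\d t$.

We use the following comparison theorem, see \cite[Theorem 1.1]{GK}. Suppose two point processes have densities $f_1,f_2$ with respect to a Poisson process of finite intensity, and each set $\{f_i>0\}$ is closed under removing points. Suppose also that
$$
\frac{f_1(\xi_1\cup\{e\})}{f_1(\xi_1)}\le\frac{f_2(\xi_2\cup\{e\})}{f_2(\xi_2)}\qquad\text{whenever }\xi_1\subset\xi_2,\ e\notin\xi_2 .
$$
Then the second process dominates the first, that is, they can be coupled so that the first is a subset of the second. The ratio \eqref{ratio} is at most one and increases with $\xi$, so we obtain the next lemma at once.

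\begin{lemma}\label{L:dom}
\begin{enumerate}
\item[(i)] $\Gamma_I$ is dominated by $\Pi_I$, and it increases stochastically with $\alpha$, $g$ and $m$.
\item[(ii)] Let $I_1,\dots,I_k\subset I$ be intervals with disjoint interiors. Under $\Gamma_I$, the family $(\xi_{I_1},\dots,\xi_{I_k})$ dominates independent networks with laws $\Gamma_{I_1},\dots,\Gamma_{I_k}$.
\item[(iii)] Let $B$ be a set of edges inside $I$. Under $\Gamma_I$, given $\xi\setminus B=\zeta$, the process $\xi\cap B$ dominates the Poisson process on $B$ with intensity $(1+cR_\zeta(s,t))^{-d/2}\lambda(\d e)$.
\end{enumerate}
\end{lemma}

By (i), $D(T)$ is nonincreasing in $\alpha$. By (ii),
\begin{equation}\label{interior}
\frac1d\,\widehat\E_T|W_t-W_s|^2=E\,R_\xi(s,t)\le D(t-s),\qquad 0\le s<t\le T.
\end{equation}
Hence in the localized case all increments are bounded in mean square, uniformly in $T$.

\subsection{The diffusion constant}

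\begin{prop}\label{P:clt}
The function $D$ is subadditive, and the limit
$$
\sigma^2=\lim_{T\to\infty}\frac{D(T)}T=\inf_{T>0}\frac{D(T)}T\in[0,1]
$$
exists. Under $\widehat\P_T$, the process $(T^{-1/2}W_{aT})_{0\le a\le1}$ converges in law to $\sigma$ times a standard Brownian motion.
\end{prop}

\begin{proof}
Subadditivity follows from \eqref{interior} and the triangle inequality for $R_\xi$. Since $D(T)\le T$, the limit exists and equals the infimum.

Fix $0\le a<b\le1$ and cut $[aT,bT]$ into intervals of length $\ell$ and a remainder. By Lemma \ref{L:dom}(ii), $R_\xi(aT,bT)$ is stochastically smaller than $\ell$ plus a sum of $\lfloor(b-a)T/\ell\rfloor$ bounded i.i.d.\ variables of mean $D(\ell)$. Letting $T\to\infty$ and then $\ell\to\infty$, we see that the positive part of $R_\xi(aT,bT)/T-\sigma^2(b-a)$ tends to zero in $L^1$. On the other hand,
$$
\sigma^2T\le D(T)\le D(aT)+E\,R_\xi(aT,bT)+D(T-bT).
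$$
Therefore $R_\xi(aT,bT)/T\to\sigma^2(b-a)$ in $L^1$. These variances determine the covariance of $\P_\xi$, so the finite dimensional distributions converge. Tightness follows from $\widehat\E_T|W_t-W_s|^4\le d(d+2)|t-s|^2$.
\end{proof}

Thus the model is diffusive precisely when $\sigma^2>0$, and it then has a nondegenerate Brownian scaling limit.

\section{Localization}\label{S:loc}

Put $\Psi(\omega)=2\int_0^\infty g(t)(1-\cos\omega t)\,\d t$. By the Chung--Fuchs criterion, the random walk on $\R$ with step density proportional to $g(|t|)$ is recurrent if and only if $\int_0^1\d\omega/\Psi(\omega)=\infty$. We can now state the first of our main results.

\begin{theorem}\label{T:loc}
\begin{enumerate}
\item[(i)] Suppose that $g(t)\ge b(t)/t^2$ for large $t$, where $b>0$ is nondecreasing and $\int^\infty\frac{\d t}{t\,b(t)}<\infty$. Then the model is localized for all sufficiently large $\alpha$.
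\item[(ii)] If the random walk is recurrent, then $D(T)\to\infty$ for every $\alpha$.
\item[(iii)] Suppose that $g$ is regularly varying at infinity and $t^2g(t)$ is eventually monotone. Then the following are equivalent: the model is localized for some $\alpha$; the random walk is transient; $\int^\infty\frac{\d t}{t^3g(t)}<\infty$.
\end{enumerate}
\end{theorem}

For example, $g(t)\asymp t^{-2}(\log t)^p$ can trap the path if and only if $p>1$. The main work lies in part (i), which we derive from a finite volume criterion.

\subsection{The core of an interval}
Fix $K>0$. For a network $\xi$ and a compact interval $I$, define
\begin{equation}\label{M}
M(I)=\max_\nu\;\frac1{|I|}\int_I\Big(1-\frac1K\|\delta_s-\nu\|^2_{\xi_I}\Big)_+\,\d s ,
\end{equation}
where $\nu$ ranges over the probability measures on $I$. The maximum is attained, because
$$
\|\delta_s-\nu\|^2=\int R(s,t)\,\nu(\d t)-\frac12\iint R\,\d\nu\,\d\nu
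$$
is weakly continuous in $\nu$. We have $0<M(I)\le1$, and $M(I)$ increases with $\xi$.

Choose a maximizer $\nu$ as a measurable function of $\xi_I$. We call $A=\{s\in I\colon\|\delta_s-\nu\|_{\xi_I}^2<K\}$ the {\it core} of $I$, and we write $\nu_A$ for the uniform distribution on $A$. For any network and any probability measure $\nu'$,
\begin{equation}\label{pyth}
\int_A\|\delta_s-\nu'\|^2\,\d s=\int_A\|\delta_s-\nu_A\|^2\,\d s+|A|\,\|\nu_A-\nu'\|^2 .
\end{equation}
The core therefore has the properties
\begin{equation}\label{core}
|A|\ge M(I)|I|,\qquad R_{\xi_I}\le4K\text{ on }A\times A,\qquad\int_A\Big(1-\frac1K\|\delta_s-\nu_A\|^2_{\xi_I}\Big)\d s\ge M(I)|I| .
\end{equation}

Let $I'$ and $I''$ be adjacent intervals with cores $A'$ and $A''$, let $I=I'\cup I''$, and put
$$
Y=\min\Big\{1,\;\frac1K\|\nu_{A'}-\nu_{A''}\|^2_{\xi_I}\Big\}.
$$
If $|I'|=|I''|$, then
\begin{equation}\label{merge}
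M(I)\ge\tfrac12\max\{M(I'),M(I'')\},\qquad M(I)\ge\tfrac12\big(M(I')+M(I'')-Y\big).
\end{equation}
The first inequality is clear, and it implies the second when $Y=1$. When $Y<1$, take $\nu=\nu_{A'}$ in \eqref{M}, integrate only over $A'\cup A''$, and apply \eqref{pyth} on $A''$ followed by \eqref{core}.

\subsection{Joining two cores}
Let
$$
u(K)=\int_{c\ge1/K}(1+9cK)^{-d/2}\,m(\d c),
$$
which is positive for large $K$. In the next lemma $I'$ and $I''$ need not have the same length.

\begin{lemma}\label{L:join}
Let $\xi$ have law $\Gamma_J$ for some interval $J\supset I$, and let $N>0$ satisfy $N\ge2d\log_+(|I|/K)$. On the event $\{\alpha\,g(|I|)\,|A'|\,|A''|\,u(K)\ge N\}$,
\begin{equation}\label{expY}
E\big[e^{NY/192}\,\big|\,\xi_{I'},\xi_{I''}\big]\le12 .
\end{equation}
\end{lemma}

\begin{proof}
Condition on $\xi_{I'}$ and $\xi_{I''}$. Let $B$ be the set of edges $(s,t,c)$ with $s\in A'$, $t\in A''$ and $c\ge1/K$, and condition also on all edges outside $B$. Color the edges in $B$ red or blue by independent fair coins. Then the two colors have density proportional to $\Phi$ with respect to two independent Poisson processes of intensity $\lambda/2$. On $B$ put
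$$
\lambda_*(\d e)=\tfrac12\,\alpha\,g(|I|)\,(1+9cK)^{-d/2}\,\d s\,\d t\,m(\d c),\qquad n=\lambda_*(B)\ge N/2 .
$$
If at least one edge of $B$ is present, then $R_\xi\le4K+K+4K=9K$ on $A'\times A''$.

{\bf Step 1:} We show that a red edge is very likely to be present. Let $\zeta$ be the set of all edges that are not red. Given $\zeta$, the probability that there is no red edge is the reciprocal of
$$
\sum_{k\ge0}\frac1{k!}\int_{B^k}\frac{\Phi(\zeta\cup\{e_1,\dots,e_k\})}{\Phi(\zeta)}\prod_{i=1}^k\frac{\lambda(\d e_i)}2 .
$$
Add the edges one at a time and use \eqref{ratio}. The first factor is at least $(1+c|I|)^{-d/2}\ge\vartheta(1+9cK)^{-d/2}$, where $\vartheta=\min(1,K/|I|)^{d/2}\ge e^{-N/4}$. Every later factor is at least $(1+9cK)^{-d/2}$. So the sum is at least $1+\vartheta(e^n-1)\ge\vartheta e^n$, and the probability of no red edge is at most $e^{-N/4}$.

{\bf Step 2:} Now condition on the red edges and suppose that there is at least one. As in Lemma \ref{L:dom}(iii), the blue edges dominate a Poisson process of intensity $\lambda_*$. Since $Y$ decreases when edges are added, we may replace them by this process. Its number of points $k$ is at least $n/2\ge N/4$, except with probability at most $e^{-n/8}\le e^{-N/16}$. Given $k$, the endpoints $s_i$ and $t_i$ are independent and uniform on $A'$ and $A''$. Write
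$$
\nu_{A'}-\nu_{A''}=\frac1k\sum_{i=1}^k(\delta_{s_i}-\delta_{t_i})-\frac1k\sum_{i=1}^k(\delta_{s_i}-\nu_{A'})+\frac1k\sum_{i=1}^k(\delta_{t_i}-\nu_{A''}).
$$
The $k$ new edges have conductance at least $1/K$. By \eqref{norm} and Cauchy--Schwarz, the first term has squared norm at most $K/k$.

Denote by $KZ'$ and $KZ''$ the squared norms of the other two terms in the networks $\xi_{I'}$ and $\xi_{I''}$. Each term is an average of $k$ i.i.d.\ centered vectors in a Hilbert space, of norm at most $2\sqrt K$ by \eqref{core}. Hoeffding's inequality in Hilbert space \cite[Theorem 3.5]{Pi} gives $P(Z'\ge z)\le2e^{-kz/8}$. Hence $Ee^{kZ'/16}\le3$, and the same holds for $Z''$. Since $Y\le3(1/k+Z'+Z'')$ and $Z',Z''$ are independent,
$$
E\,e^{kY/48}\le9e^{1/16}\le10 .
$$
On the two exceptional events we use $Y\le1$. Altogether the left side of \eqref{expY} is at most $10+(e^{-N/4}+e^{-N/16})e^{N/192}\le12$.
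\end{proof}

By the inequalities of Jensen and Markov, \eqref{expY} implies the conditional bounds
\begin{equation}\label{Ybounds}
E\,e^{\theta Y}\le e^{480\,\theta/N}\quad(0\le\theta\le N/192),\qquad EY\le\frac{480}N,\qquad P(Y=1)\le12e^{-N/192}.
\end{equation}

\subsection{A finite volume criterion}

\begin{prop}\label{P:crit}
There is a constant $C_0$, depending only on $d$, with the following property. Let $\ell,K>0$, and put $\ell_j=2^j\ell$ and $N_j=\frac1{100}\alpha\,u(K)\,\ell_j^2\,g(3\ell_j)$. If
\begin{equation}\label{fsc}
K\ge C_0D^*(\ell),\qquad N_j\ge C_0\big(j+1+\log_+(\ell/K)\big)\ \text{ for all }j\ge0,\qquad\sum_{j\ge0}\frac1{N_j}\le\frac1{C_0},
\end{equation}
then the model is localized.
\end{prop}

\begin{proof}
Put $\theta_j=20(j+2)$. We take $C_0$ so large that \eqref{fsc} implies
$$
K\ge3e^{31}D^*(\ell),\qquad N_j\ge192\,\theta_j,\qquad N_j\ge2d\log_+(3\ell_j/K),\qquad\sum_j\frac{240}{N_j}\le\frac15 .
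$$
Call an interval $I$ {\it good} if $M(I)\ge\frac1{10}$. Lemma \ref{L:join} applies with $N=N_j$ to two adjacent good intervals, each of length at least $\ell_j$ and of total length at most $3\ell_j$.

{\bf Step 1:} We show that long intervals are good with very high probability. Let $M_j$ be $M([0,\ell_j])$ under $\Gamma_{[0,\ell_j]}$. Write $M^\circ=M\1\{M\ge\frac1{10}\}$, and define
$$
a_j=-\frac1{\theta_j}\log E\,e^{-\theta_jM_j^\circ},\qquad a_j'=a_j-\frac{240}{N_j}.
$$
Taking $\nu$ uniform in \eqref{M} and using \eqref{interior}, we get $E(1-M_0)\le D^*(\ell)/(2K)$. Hence $P(M_0<\frac45)\le e^{-31}$. It follows that $Ee^{-40M_0^\circ}\le e^{-32}+e^{-31}\le e^{-30}$, that is, $a_0\ge\frac34$.

Let $I'$ and $I''$ be the halves of $[0,\ell_{j+1}]$. By \eqref{merge},
$$
2M_{j+1}\ge M^\circ(I')+M^\circ(I'')-Y\,\1\{I'\text{ and }I''\text{ are good}\}.
$$
We first condition on $\xi_{I'},\xi_{I''}$ and use \eqref{Ybounds}. Then we use Lemma \ref{L:dom}(ii), which applies because $M^\circ$ increases with the network. This gives
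\begin{equation}\label{rec}
E\,e^{-2\theta_jM_{j+1}}\le e^{480\theta_j/N_j}\Big(E\,e^{-\theta_jM_j^\circ}\Big)^2=e^{-2\theta_ja_j'}.
\end{equation}
Note that $\theta_{j+1}\le\frac32\theta_j$. If $a_j'\ge\frac12$, then Jensen's and Markov's inequalities applied to \eqref{rec} yield
\begin{align*}
E\,e^{-\theta_{j+1}M^\circ_{j+1}}&\le E\,e^{-\theta_{j+1}M_{j+1}}+P\big(M_{j+1}<\tfrac1{10}\big)\\
&\le e^{-\theta_{j+1}a_j'}+e^{-2\theta_j(a_j'-1/10)}\le e^{-\theta_{j+1}a_j'}\big(1+e^{-\theta_j/20}\big).
\end{align*}
Thus $a_{j+1}\ge a_j-240/N_j-e^{-(j+2)}/60$. The total of all these losses is less than $\frac14$, so by induction $a_j\ge a_j'\ge\frac12$ for all $j$. Consequently
\begin{equation}\label{bad}
P\big(M_j<\tfrac1{10}\big)\le e^{-\theta_ja_j}\le e^{-10(j+2)}.
\end{equation}
By Lemma \ref{L:dom}(ii), the same bound holds for any interval of length $\ell_j$ inside a larger system.

{\bf Step 2:} We connect $0$ to $T$ through a chain of cores. By subadditivity we may assume that $T/\ell$ is an integer and at least $2$. Write $T/\ell=2(2^n-1)+r$ with $n\ge1$ and $0\le r<2^{n+1}$. Start from the sequence $1,2,\dots,2^{n-1},2^{n-1},\dots,2,1$ and insert the powers of two in the binary expansion of $r$ into its increasing half. We obtain a partition of $[0,T]$ into consecutive intervals $J_1,\dots,J_k$ with the following properties. Their lengths are among the $\ell_j$, and each length occurs at most three times. Neighboring lengths differ by a factor of at most $2$, and $|J_1|=|J_k|=\ell$.

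Let $A_i$ be the core of $J_i$, and decompose
$$
\delta_0-\delta_T=(\delta_0-\nu_{A_1})+\sum_{i<k}(\nu_{A_i}-\nu_{A_{i+1}})+(\nu_{A_k}-\delta_T).
$$
Lemma \ref{L:net}(iii), applied to the intervals $J_1$, $J_i\cup J_{i+1}$ and $J_k$, gives
$$
R_\xi(0,T)\le4\ell+2\sum_{i<k}\Delta_i,\qquad\Delta_i=\|\nu_{A_i}-\nu_{A_{i+1}}\|^2_{\xi_{J_i\cup J_{i+1}}}.
$$
Let $\ell_j$ be the smaller of $|J_i|$ and $|J_{i+1}|$. We always have $\Delta_i\le3\ell_j$, and $\Delta_i=KY$ if $Y<1$. By \eqref{Ybounds} and \eqref{bad},
$$
E\Delta_i\le\frac{480K}{N_j}+3\ell_j\Big(2e^{-10(j+2)}+12e^{-20(j+2)}\Big).
$$
Each $j$ arises for at most six values of $i$, and the right side is summable in $j$. So $D(T)$ is bounded uniformly in $T$.
\end{proof}

\subsection{Proof of Theorem \ref{T:loc}}
(i) Fix $\ell$ so large that $g(t)\ge b(t)/t^2$ for $t\ge\ell$. Fix $K\ge C_0\ell$ with $u(K)>0$. Then $K\ge C_0D^*(\ell)$ for every $\alpha$, and $N_j\ge\alpha\,u(K)\,b(3\ell_j)/900$. Since $b$ is nondecreasing, the assumption gives $\sum_j1/b(3\ell_j)<\infty$, and hence also $b(3\ell_j)/(j+1)\to\infty$. Therefore \eqref{fsc} holds for large $\alpha$.

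(ii) This is an argument of Mermin--Wagner type. For a deterministic $\varphi\in H^1(\R)$, Lemma \ref{L:dom}(i) gives
$$
E\,\Ecal_\xi(\varphi)\le\int\varphi'^2+\alpha m_1\iint_{s<t}g(t-s)\big(\varphi(t)-\varphi(s)\big)^2=\frac1{2\pi}\int|\widehat\varphi(\omega)|^2\big(\omega^2+\alpha m_1\Psi(\omega)\big)\,\d\omega .
$$
Taking expectations in \eqref{norm} and optimizing over $\varphi$, we find
$$
D(T)\ge\frac1\pi\int_\R\frac{1-\cos\omega T}{\omega^2+\alpha m_1\Psi(\omega)}\,\d\omega .
$$
Restrict the integral to $|\omega|>\eps$, apply the Riemann--Lebesgue lemma, and let $\eps\to0$. Since $\Psi(\omega)/\omega^2$ is bounded below near zero, recurrence implies $D(T)\to\infty$.

(iii) Put $b(t)=t^2g(t)$. If the integral is finite, then $b$ is eventually nondecreasing, and (i) gives localization. By (ii), localization implies transience. It remains to show that the walk is recurrent if the integral is infinite. We have
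$$
\Psi(\omega)\le\omega^2\int_0^{1/\omega}b(t)\,\d t+4\int_{1/\omega}^\infty\frac{b(t)}{t^2}\,\d t\qquad(\omega>0).
$$
If $b$ is bounded, this is $O(\omega)$, and the walk is recurrent. Otherwise $b$ is eventually nondecreasing, and divergence of the integral forces it to be slowly varying. Karamata's theorem then gives $\Psi(\omega)\le C\omega\,b(1/\omega)$ for small $\omega$, so that $\int_0^1\d\omega/\Psi(\omega)=\infty$.
\qed

\section{Diffusive behavior}\label{S:diff}

By Lemma \ref{L:net}(iv), $\sigma^2$ is at least the infimum over $0<x<T$ of the probability that $x$ is uncovered. Since the edges are Poisson given the path, this probability is
\begin{equation}\label{uncovered}
P(x\in U)=\widehat\E_T\exp\bigg\{-\alpha\int_0^x\!\!\int_x^Tg(t-s)V(W_t-W_s)\,\d t\,\d s\bigg\}=\frac{Z_xZ_{T-x}}{Z_T}.
\end{equation}
If $\int t\,g(t)\,\d t<\infty$, the exponent is bounded. In the cases that concern us it is not, and we have to use the spreading of the path in order to prove that the path spreads.

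\subsection{Weak coupling}

\begin{theorem}\label{T:weak}
Let $\Lambda=\int_0^\infty G(r)\,v(r)\,\d r$. If $\alpha\Lambda<1/e$, then $\sigma^2\ge1/e$.
\end{theorem}

\begin{proof}
A {\it past} is a measurable map $y\colon(-\infty,0)\to\R^d$. Given a past, we extend the path by $W_s=y_s$ for $s<0$ and set
$$
H^y_S=\alpha\int_0^S\!\!\int_{-\infty}^tg(t-s)V(W_t-W_s)\,\d s\,\d t,\qquad Z_S^y=\E\,e^{H^y_S},\qquad\Theta_T=\sup_y\,\sup_{S\le T}\frac{Z^y_S}{Z_S}.
$$
We have $\Theta_0=1$. Both $\log Z_S^y$ and $\log Z_S$ are Lipschitz in $S$ with constant $\alpha V(0)G(0)$, so $\Theta_T$ is continuous in $T$. We claim that
\begin{equation}\label{boot}
\log\Theta_T\le\alpha\Lambda\,\Theta_T .
\end{equation}
If $\alpha\Lambda<1/e$, this excludes the value $\Theta_T=e$. By continuity $\Theta_T<e$ for all $T$. Conditioning on the path up to time $x$ and using $V\ge0$, we get $Z_T\le\Theta_TZ_xZ_{T-x}$, and the theorem follows from \eqref{uncovered}.

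To prove \eqref{boot}, fix $y$ and $S\le T$. Let $\E^y$ refer to the following joint law. The path has density $e^{H^y_S}/Z^y_S$. Given the path, the edges $(s,t)$ with $0<t<S$ and $-\infty<s<t$ form a Poisson process of intensity $\alpha g(t-s)V(W_t-W_s)$. Let $U$ be the set of uncovered times in $[0,S]$.

{\bf Step 1:} If $f\ge0$ depends only on the path up to time $t$, then
\begin{equation}\label{insert}
\E^y[f]\le\Theta_T\,\E^y\big[f\,\1_U(t)\big].
\end{equation}
Indeed, the path on $(-\infty,t)$, seen from the space-time point $(t,W_t)$, is again a past $y'$. By the Markov property,
$$
Z^y_S\,\E^y[f]=\E\big[f\,e^{H^y_t}Z^{y'}_{S-t}\big]\le\Theta_T\,\E\big[f\,e^{H^y_t}\big]Z_{S-t}.
$$
Requiring $t$ to be uncovered removes exactly the interaction across $t$. Therefore $\E[fe^{H^y_t}]Z_{S-t}=Z^y_S\,\E^y[f\1_U(t)]$, which proves \eqref{insert}.

{\bf Step 2:} Given the edges, the law of the path is $\P$ weighted by the product of $V(W_t-W_s)$ over all edges. This weight depends only on the increments of $W$ over the covered part of $[0,S]$. This is also true of the edges with $s<0$, because they cover $(0,t)$. So, given the edges, $W_t$ is the sum of a centered Gaussian vector of variance $\tau(t)=|U\cap[0,t]|$ in each coordinate and an independent vector. By \eqref{v} and \eqref{insert}, for every $z\in\R^d$,
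$$
\E^y\,V(W_t-z)\le\Theta_T\,\E^y\big[v(\tau(t))\,\1_U(t)\big].
$$

{\bf Step 3:} Let $X=\alpha\int_0^S\int_{-\infty}^0g(t-s)V(W_t-y_s)\,\d s\,\d t$. Then $Z_S/Z_S^y=\E^ye^{-X}$. By Jensen's inequality and Step 2,
$$
\log\frac{Z^y_S}{Z_S}\le\E^y[X]\le\alpha\,\Theta_T\,\E^y\int_0^SG(t)\,v(\tau(t))\,\1_U(t)\,\d t .
$$
Now $G(t)\le G(\tau(t))$ and $\d\tau=\1_U\,\d t$. So the last integral is at most $\Lambda$ for every configuration of edges. This proves \eqref{boot}.
\end{proof}

\subsection{The borderline memory}

\begin{theorem}\label{T:ohmic}
Suppose that $g(t)\le Ct^{-2}(\log t)^p$ for $t\ge2$, with $0\le p<1$, and that $v(r)\le Cr^{-\kappa/2}$ for some $\kappa>0$. Then $\sigma^2>0$ for every $\alpha>0$.
\end{theorem}

Let $\pi$ be the Poisson process of edges on the whole line with intensity $\lambda$. Almost surely, only finitely many edges have an endpoint in a given bounded set. Define
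$$
{\rm cap}_r(x)=\min\big\{\Ecal_\pi(\varphi)\colon\varphi(x)=1,\ \varphi=0\text{ outside }(x-r,x+r)\big\},\qquad h(r)=E\,{\rm cap}_r(0).
$$
The function $h$ is finite and nonincreasing. For $p=0$, $\pi$ is a continuum form of critical long range percolation. On the lattice, that model is recurrent \cite{Be} and its resistances grow polynomially \cite{DFH}. We need a slower rate, but in expectation, and we prove it directly.

\begin{lemma}\label{L:cap}
Under the assumption on $g$ in Theorem \ref{T:ohmic}, $h(r)=O((\log r)^{-q})$ as $r\to\infty$, for every $q>0$.
\end{lemma}

\begin{proof}
Constants may depend on $\alpha$, but not on the large parameter $r$. We show that
\begin{equation}\label{caprec}
h(2r^4)\le C(\log r)^{p-1}h(r)+Cr^{-1/2}.
\end{equation}
Along $r_k=\exp(5^k)$ this gives $h(r_k)=O(\rho^k)$ for every $\rho>0$, and the lemma follows by monotonicity.

{\bf Step 1:} Let $\varphi(x)=\min\{1,\log_+(r^4/|x|)/\log r\}$. It equals $1$ for $|x|\le r^3$ and $0$ for $|x|\ge r^4$, and $\int\varphi'^2\le Cr^{-3}$. Since $\varphi$ is even, the substitution $|s|=e^x$, $|t|=e^y$ gives
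$$
\iint\frac{(\varphi(t)-\varphi(s))^2}{(t-s)^2}\,\d s\,\d t\le\iint\frac{(\varphi(e^y)-\varphi(e^x))^2}{\sinh^2((y-x)/2)}\,\d x\,\d y\le C\int\Big(\frac{\d}{\d x}\varphi(e^x)\Big)^2\d x=\frac C{\log r}.
$$
We use this for $t-s\le r^5$, and bound the contribution of the remaining pairs by $Cr^4G(r^5)$. This yields
\begin{equation}\label{Q}
Q:=\iint_{s<t}g(t-s)\big(\varphi(t)-\varphi(s)\big)^2\,\d s\,\d t\le C(\log r)^{p-1}.
\end{equation}
Call an edge {\it long} if its length exceeds $r^2$. Let $\Ecal^{\rm sh}$ be $\Ecal_\pi$ with the long edges omitted. Then
\begin{equation}\label{short}
E\,\Ecal^{\rm sh}(\varphi)\le\Big(1+\alpha m_1\int_0^{r^2}t^2g(t)\,\d t\Big)\int\varphi'^2\le Cr^{-1/2}.
\end{equation}

{\bf Step 2:} We modify $\varphi$ so that most long edges carry no energy. For a long edge $e$, let $x_e$ be the endpoint closer to the origin and $y_e$ the other one. Call $e$ {\it isolated} if $r\le|x_e|\le r^4$ and no other long edge has an endpoint within distance $2r$ of $x_e$ or $y_e$. For such an edge, let $\psi_e$ be the minimizer that defines ${\rm cap}_r(x_e)$ in the network $\pi\setminus\{e\}$. Put
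$$
\widetilde\varphi=\varphi+\sum_{e\text{ isolated}}\big(\varphi(y_e)-\varphi(x_e)\big)\psi_e .
$$
Then $\widetilde\varphi(0)=1$, and $\widetilde\varphi=0$ outside $(-2r^4,2r^4)$. The intervals $(x_e-r,x_e+r)$ are disjoint, and each contains no endpoint of a long edge other than $x_e$. Hence $\widetilde\varphi$ takes equal values at the two ends of an isolated edge, and it agrees with $\varphi$ at both ends of every other long edge.

Any edge has endpoints in at most two of these intervals. Therefore
$$
\Ecal^{\rm sh}(\widetilde\varphi)\le2\,\Ecal^{\rm sh}(\varphi)+4\sum_{e\text{ isolated}}\big(\varphi(y_e)-\varphi(x_e)\big)^2\,\Ecal_{\pi\setminus\{e\}}(\psi_e).
$$
By the Mecke formula for Poisson processes and translation invariance, the last sum has expectation at most $\alpha V(0)\,Q\,h(r)$.

It remains to estimate the energy of $\varphi$ on the long edges that are not isolated. Those with $|x_e|>r^4$ contribute nothing. Those with $|x_e|<r$ contribute only if $|y_e|>r^3$, and their expected contribution is at most $CrG(r^3-r)$. For the others, some second long edge has an endpoint in a prescribed set of measure $8r$. By the Mecke formula, they contribute at most $CQ\,rG(r^2)$ in expectation. Both bounds are $O(r^{-1/2})$. Together with \eqref{Q} and \eqref{short}, this proves \eqref{caprec}.
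\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ohmic}]
By Lemma \ref{L:dom}(i) we can couple $\xi\subset\pi$. Then $R_\xi(s,t)\ge1/{\rm cap}_{t-s}(s)$ by \eqref{norm}. With $a=\min(\kappa/2,1)$ we have $v(r)\le Cr^{-a}$ for all $r>0$. By \eqref{mixture} and Jensen's inequality,
$$
\widehat\E_TV(W_t-W_s)=E\,v\big(R_\xi(s,t)\big)\le C\min\{1,h(t-s)^a\},
$$
uniformly in $T$. Jensen's inequality in \eqref{uncovered} now gives
$$
\sigma^2\ge\exp\bigg\{-C\alpha\int_0^\infty t\,g(t)\min\{1,h(t)^a\}\,\d t\bigg\},
$$
and the integral is finite by Lemma \ref{L:cap}.
\end{proof}

\section{Application: The self-trapping transition for power law memory}\label{S:phase}

We return to the kernels of the introduction and put the preceding results together.

\begin{theorem}[The phase diagram]\label{T:phase}
Let $g(t)\asymp(1+t)^{-\gamma}$ with $\gamma>1$, and let $V$ have decay exponent $\kappa$.
\begin{enumerate}
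\item[(i)] If $\gamma\ge2$, the model is diffusive for every $\alpha>0$.
\item[(ii)] If $2-\kappa/2<\gamma<2$, there are constants $0<\alpha_{\rm diff}\le\alpha_c<\infty$ such that the model is diffusive for $\alpha<\alpha_{\rm diff}$, and localized if and only if $\alpha>\alpha_c$. For each $\alpha\le\alpha_c$ there is a $\delta>0$ such that, for all large $T$,
\begin{equation}\label{gap}
\sup_{S\le T}D(S)\ge\delta\,\bigg(\frac{T^{2-\gamma}}{\log T}\bigg)^{2/\kappa}.
\end{equation}
\item[(iii)] If $\gamma\le2-\kappa/2$, the model is localized for every $\alpha>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is contained in Theorem \ref{T:ohmic}. From now on let $\gamma<2$.

{\bf Step 1:} We rewrite the criterion \eqref{fsc}. For $L\ge1$ we have $1+9cK\le9L(1+cK/L)$. Also $m((0,1/K))\le2^{d/2}v(K)$. Hence
$$
u(K)\ge(9L)^{-d/2}\big(v(K/L)-2^{d/2}v(K)\big).
$$
Fixing $L$ large, we find $K_0\ge1$ and $\delta_0>0$ such that $u(K)\ge\delta_0K^{-\kappa/2}$ for $K\ge K_0$. For $\ell\ge1$, $N_j$ is therefore at least a constant multiple of $\alpha K^{-\kappa/2}\ell^{2-\gamma}2^{(2-\gamma)j}$. By Proposition \ref{P:crit} there is a constant $C_1$, independent of $\alpha$, such that the model is localized as soon as some $\ell\ge1$ and $K$ satisfy
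\begin{equation}\label{fsc2}
K\ge\max\{K_0,\,C_0D^*(\ell)\},\qquad\alpha\,K^{-\kappa/2}\ell^{2-\gamma}\ge C_1\big(1+\log_+(\ell/K)\big).
\end{equation}

{\bf Step 2:} We prove (ii). Here $G(r)v(r)\asymp(1+r)^{1-\gamma-\kappa/2}$ is integrable. By Theorem \ref{T:weak} the model is diffusive for small $\alpha$, and by Theorem \ref{T:loc} it is localized for large $\alpha$. Let $\alpha_c$ be the infimum of the localized couplings. Since $D$ is nonincreasing in $\alpha$, every $\alpha>\alpha_c$ is localized.

Suppose that $\alpha$ is localized. Fix $K>\max\{K_0,C_0\sup_TD(T)\}$, and then $\ell$ so large that the second inequality in \eqref{fsc2} is strict. For fixed $\ell$, $D^*(\ell)$ is continuous in $\alpha$, because the double integral in \eqref{model} is bounded. So \eqref{fsc2} persists for slightly smaller couplings. It follows that $\alpha_c$ itself is not localized.

If $\alpha\le\alpha_c$, the second inequality in \eqref{fsc2} must fail for every $\ell\ge1$ with $K=\max\{K_0,C_0D^*(\ell)\}$. This gives \eqref{gap}.

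{\bf Step 3:} Let $\gamma\le2-\kappa/2$ and $\alpha>0$. We show that $\sigma^2=0$. Split $[0,3\ell]$ into three intervals of length $\ell$. Let $\zeta$ be the set of edges of $\xi$ that lie inside one of them, and let $R_1,R_2,R_3$ be the resistances of $\zeta$ across the three intervals. Under $\P_\zeta$ the increments in different intervals are independent, so $R_\zeta(0,3\ell)=R_1+R_2+R_3$.

Let $B$ be the set of edges with $s\in[0,\ell]$, $t\in[2\ell,3\ell]$ and $c\ge1/\ell$. For such an edge,
$$
\langle\delta_{3\ell}-\delta_0,\delta_t-\delta_s\rangle_\zeta=\langle\delta_\ell-\delta_0,\delta_\ell-\delta_s\rangle_\zeta+R_2+\langle\delta_{3\ell}-\delta_{2\ell},\delta_t-\delta_{2\ell}\rangle_\zeta\ge R_2 ,
$$
since the first and last terms are nonnegative by the triangle inequality for $R_\zeta$. By Lemma \ref{L:net}(ii), adding this edge to $\zeta$ lowers the resistance between $0$ and $3\ell$ by at least $R_2^2/(4\ell)$.

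By Lemma \ref{L:dom}(iii), given $\xi\setminus B$, the number of edges in $B$ dominates a Poisson variable of mean $\alpha\,\ell^2g(3\ell)u(\ell)$. This mean is bounded below for large $\ell$. So there is such an edge with conditional probability at least some $q>0$ independent of $\ell$, and
$$
D(3\ell)\le E\Big[R_1+R_3+R_2-\frac{qR_2^2}{4\ell}\Big]\le3D(\ell)-\frac{qD(\ell)^2}{4\ell}.
$$
The last inequality uses Lemma \ref{L:dom}(ii) and the fact that $x-qx^2/(4\ell)$ is increasing and concave on $[0,\ell]$. Dividing by $\ell$ and letting $\ell\to\infty$ gives $q\sigma^4\le0$.

{\bf Step 4:} By Step 3, $D^*(\ell)=o(\ell)$. Take $K=\eps\ell$ in \eqref{fsc2}. Since $\ell^{2-\gamma-\kappa/2}\ge1$, the second inequality holds for all $\ell\ge1$ once $\alpha\eps^{-\kappa/2}\ge C_1(1+\log(1/\eps))$. This is true for small $\eps$. With $\eps$ fixed, the first inequality holds for large $\ell$. This proves (iii).
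\end{proof}

\begin{remark}[Occupation measures]
The two phases are distinguished by their limits in the compactification of \cite{MV16}. In the localized phase $\widehat\E_T\int|x|^2L_T(\d x)$ is bounded, by \eqref{interior}. So the laws of $L_T$ are tight without any shift, and every limit is concentrated on single orbits of full mass. In the diffusive phase the proof of Proposition \ref{P:clt} gives $\widehat\E_T\iint V(x-y)L_T(\d x)L_T(\d y)\to0$. So $L_T$ totally disintegrates, and its limit is the empty collection.
\end{remark}

\begin{remark}[The Coulomb potential]
Let $d=3$. The potentials $(\eps^2+|x|^2)^{-1/2}$ have $\kappa=1$ and $m(\d c)=(2\pi c)^{-1/2}e^{-c\eps^2/2}\d c$, which increases as $\eps\downarrow0$. For fixed $T$ the Coulomb weight has finite moments of all orders (see \cite[Section 5]{MV16}). So $D(T)$ decreases to its value for $V(x)=1/|x|$. Moreover $v(r)\le r^{-1/2}$ uniformly in $\eps$. Hence the Coulomb model is localized at every coupling if $1<\gamma\le\frac32$. If $\frac32<\gamma<2$, it has $D(T)\ge T/e$ at weak coupling and is localized at strong coupling. Our proof of Theorem \ref{T:ohmic} does not cover singular potentials.
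\end{remark}

\begin{remark}[Open questions]
We have not shown that $\alpha_{\rm diff}$ can be taken equal to $\alpha_c$. The bound \eqref{gap} only excludes an intermediate phase with slower spreading. For $g(t)\asymp t^{-2}\log t$, Theorem \ref{T:loc} rules out localization, but we do not know whether $\sigma^2>0$ at strong coupling.
\end{remark}

\end{document}
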